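# The extremal function for clique immersions, with applications to colouring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the maximum number of edges in an $n$-vertex graph with no immersion of $K_t$, weak or strong, is $(1+o(1))(tn-t^2/2)$ as $t\to\infty$, uniformly in $n\ge t$. It follows that graphs with no strong $K_t$-immersion are $(3/2+o(1))t$-colourable, and that the Lescure–Meyniel conjecture holds asymptotically for graphs of bounded clique number. We also show that minimum degree $t$ does not force a $K_t$-immersion, even asymptotically, which answers a question of Dvořák and Yepremyan. Finally, we prove the conjecture that graphs with no totally odd strong $K_t$-immersion are $O(t)$-colourable.

## 1. Introduction

All graphs are finite and simple. An *immersion* (or *weak immersion*) of $K_t$ consists of $t$ distinct *branch vertices* and pairwise edge-disjoint paths, one joining each pair of branch vertices. It is *strong* if no branch vertex is internal to one of the paths. It is *totally odd* if every path has odd length.

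The immersion analogue of Hadwiger's conjecture states that every graph $G$ contains an immersion of $K_{\chi(G)}$. Lescure and Meyniel [18] posed the strong form, and Abu-Khzam and Langston [1] the weak form. The weak form is known for $\chi(G)\le7$ [8, 18]. Both forms are known for independence number $\alpha(G)\le2$ [5, 6].

### Previous bounds

**Degree.** DeVos, Dvořák, Fox, McDonald, Mohar and Scheide [7] proved that minimum degree $200t$ forces a strong $K_t$-immersion. Dvořák and Yepremyan [9] lowered this to $11t+7$. Gauthier, Le and Wollan [11] obtained $7t+7$ for weak immersions. In terms of average degree, these results give $22t+14$ and $14t+14$.

Let $f(t)$ be the least minimum degree that forces a weak $K_t$-immersion. The best known lower bound was $f(t)\ge t$ for $t\ge8$ [4, 7]. Dvořák and Yepremyan [9, Problem 2] asked whether always $f(t)\le t$. A positive answer would imply the Abu-Khzam–Langston conjecture.

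**Chromatic number.** Chromatic number $3.54t+4$ forces a weak $K_t$-immersion [11], and $11t+8$ forces a strong one [9]. Liu, Wang and Yang [19] proved the conjecture asymptotically for graphs that exclude a fixed bipartite subgraph.

**Parity.** Jiménez, Quiroz and Thraves Caro [12] conjectured that the immersion of $K_{\chi(G)}$ can be taken strong and totally odd. Echeverría, Jiménez, Mishra, Pastine, Quiroz and Yépez [10] conjectured that graphs with no totally odd strong $K_t$-immersion are at least $O(t)$-colourable.

A bound of $O(t^2)$ follows from work of Kawarabayashi [14]. McFarland [21] proved a linear bound for weak immersions by odd trails, and left the strong case open. Bustamante [2] proved the bound $3(t-1)\log\alpha$ for independence number $\alpha\ge2$, and asked whether $\log\alpha$ can be replaced by $o(\log\alpha)$.

### New results

**Theorem 1.** *For every $\varepsilon>0$ there is $d_0$ such that the following holds for all integers $n>d\ge d_0$. Every $n$-vertex graph with at least $dn-\binom{d+1}2$ edges contains a strong immersion of a complete graph of order at least $(1-\varepsilon)d$.*

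This is asymptotically sharp. The join of $K_{t-2}$ with an independent set has $(t-2)n-\binom{t-1}2$ edges, and only $t-2$ of its vertices have degree at least $t-1$. So the extremal number for $K_t$-immersions, weak or strong, is
$$(1+o(1))\,(tn-t^2/2)$$
as $t\to\infty$, uniformly in $n\ge t$. In particular, the average degree needed to force a $K_t$-immersion is $(2+o(1))t$.

**Corollary 2.** *As $\chi(G)\to\infty$, the following hold.*

1. *Every graph $G$ contains a strong clique immersion of order $(2/3-o(1))\chi(G)$.*
2. *For fixed $s$, every $K_s$-free graph $G$ contains a strong clique immersion of order $(1-o(1))\chi(G)$.*

Part 1 replaces both coefficients $3.54$ and $11$ by $3/2+o(1)$. It also gives a clique immersion of order $(2/3-o(1))n/\alpha$ as $n/\alpha\to\infty$. The conjectured order is $n/\alpha$ [3], and the previous bound for large $\alpha$ was about $n/(2\alpha)$ [2].

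**Theorem 3.** *For every integer $s\ge1$ there is a $(156s-1)$-regular graph with no weak immersion of $K_{155s}$.*

So the question of Dvořák and Yepremyan has a negative answer, and
$$156\lfloor t/155\rfloor\le f(t)\le(2+o(1))t.$$
Minimum degree alone cannot prove even the asymptotic form of the immersion conjecture.

**Theorem 4.** *For every integer $t\ge1$, every graph with no totally odd strong immersion of $K_t$ is $10^4t$-colourable.*

This proves the conjecture from [10]. It also solves Problem 3 of [2], with no dependence on $\alpha$. We have not optimised the constant. The exact conjectures of [1, 12, 18] remain open.

Sections 2–4 prove Theorem 1. A minimal dense subgraph turns out to have exactly the edge expansion needed to route a clique fractionally between random branch vertices. We then round this routing. Section 5 proves Corollary 2. Sections 6 and 7 prove Theorems 3 and 4 and can be read independently.

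## 2. Preparations for Theorem 1

For a vertex set $S$, let $\partial S$ be the number of edges with exactly one end in $S$, and let $\operatorname{vol}(S)=\sum_{x\in S}\deg x$. Write $z_+=\max(z,0)$. A *$T$-path* is a path with distinct ends in $T$ and no internal vertex in $T$.

Fix $0<\varepsilon<1/3$, let $d$ be large, and let $G$ satisfy the hypothesis of Theorem 1. Put
$$k=\lfloor d/(1+2\varepsilon)\rfloor .$$
It suffices to find a strong clique immersion of order at least $(1-3\varepsilon)d$.

### A well-connected subgraph

The next lemma combines Mader's minimal dense subgraph argument [20] with a sublinear correction in the spirit of Komlós and Szemerédi [16]. From here to the end of Section 4, $n$ and $m$ denote the numbers of vertices and edges of the subgraph $H$ that it provides.

**Lemma 5.** *$G$ has a nonempty subgraph $H$ with the following properties.*

(a) *$H$ has minimum degree at least $k$ and at most $(n-k)^2/2$ non-edges, and $m\le2kn$.*

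(b) *Every $S\subseteq V(H)$ satisfies $\partial S\ge\frac k2\min(|S|,\,n-|S|,\,k,\,n-k)$.*

(c) *If $n\ge2k$ and $0<\operatorname{vol}(S)\le m$, then*
$$\partial S\ge\frac{\varepsilon}{128}\operatorname{vol}(S)\,\min\Big(1,\big(k^2/\operatorname{vol}(S)\big)^{1/5}\Big).$$

*Proof.* For $x>0$ define the nondecreasing functions
$$\psi_0(x)=\min(x,k),\qquad \psi_1(x)=\varepsilon k\big(1-(k/x)^{1/5}\big)_+ .$$
Put $\phi_i(s)=\int_0^s\psi_i$ and $\phi=\phi_0+\phi_1$. We have $\psi_0(x)+\psi_1(x)\le\min(x,(1+\varepsilon)k)$. So, with $N=|V(G)|$,
$$dN-\frac{d^2}2-\phi(N)\ge\int_0^N\big(\min(x,d)-\min(x,(1+\varepsilon)k)\big)\,dx\ge\frac{(\varepsilon k)^2}2\ge\frac d2 .$$
Hence $e(G)\ge\phi(N)$. Let $H$ be a minimal nonempty subgraph with $e(H)\ge\phi(|V(H)|)$.

Then $m=\lceil\phi(n)\rceil\le2kn$, and every proper subset $S$ of $V(H)$ spans at most $\phi(|S|)$ edges. Since $\phi(s)=s^2/2>\binom s2$ for $1\le s\le k$, we have $n>k$. Every degree is at least $\phi(n)-\phi(n-1)\ge k$. Also $m\ge kn-k^2/2$, which gives the bound on non-edges. This proves (a).

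If $0<s=|S|\le n/2$, then $\partial S\ge I_0+I_1$, where
$$I_i=\phi_i(n)-\phi_i(s)-\phi_i(n-s)=\int_0^s\big(\psi_i(x+n-s)-\psi_i(x)\big)\,dx\ge0 .$$
Part (b) follows from three cases.

- If $s\ge k$, then $I_0=k^2/2$.
- If $s<k\le n-s$, then $I_0=ks-s^2/2\ge ks/2$.
- If $n-s<k$, then $s^2+(n-s)^2\le kn$, so $I_0\ge k(n-k)/2$.

For (c), let $\rho(z)=\min(z,z^{4/5})$. We first show that
$$\partial S\ge\frac\varepsilon{16}k^2\rho(s/k)\qquad\text{whenever } s=|S|\le n/2. \tag{1}$$
For $s\le2k$, part (b) gives $\partial S\ge ks/4$, which suffices. For $s\ge2k$,
$$I_1\ge\int_{s/2}^s\big(\psi_1(2x)-\psi_1(x)\big)\,dx\ge\frac s2\,\varepsilon k\,(1-2^{-1/5})(k/s)^{1/5}\ge\frac\varepsilon{16}k^2(s/k)^{4/5}.$$

Now suppose $v=\operatorname{vol}(S)\le m$. Let $S'$ be $S$ or its complement, chosen with $|S'|\le n/2$. Then $v\le\operatorname{vol}(S')\le4k|S'|+\partial S$. If $\partial S\ge v/2$, we are done. Otherwise $|S'|\ge v/(8k)$, and (c) follows from (1) and $\rho(z/8)\ge\rho(z)/8$. ∎

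### Almost all pairs suffice

An *$\eta$-frame* is a set $T$ of at least $(1-\eta)k$ vertices, together with edge-disjoint $T$-paths joining all but at most $\eta k^2$ pairs of $T$.

**Lemma 6.** *If $0<\eta<1$ and $H$ has an $\eta$-frame, then $H$ has a strong clique immersion of order at least $(1-5\sqrt\eta)k-1$.*

*Proof.* We may assume that this number is positive. Let $\Gamma$ be the graph on $T$ formed by the joined pairs. Delete the at most $2\sqrt\eta k$ vertices that have more than $\sqrt\eta k$ non-neighbours in $\Gamma$. Set aside a set $R$ of $\lceil2\sqrt\eta k\rceil$ remaining vertices, and let $T'$ be the rest.

Join the non-adjacent pairs $u,v\in T'$ greedily by edge-disjoint paths $urv$ of $\Gamma$ with $r\in R$. Each $r$ for which $ur$ is absent or already used accounts for a different non-edge at $u$, other than $uv$. So fewer than $\sqrt\eta k$ choices are excluded at $u$. The same holds at $v$, so a choice remains.

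Replace the edges of $\Gamma$ by their $T$-paths and shorten the resulting walks to paths. This gives a strong immersion with branch set $T'$. ∎

### Rounding

Let $w$ be a nonnegative weighting of the edges of a hypergraph, with total weight $|w|$. The *load* $w(z)$ of a vertex $z$ is the total weight of the edges containing it. The *overload* of $w$ is $\sum_z(w(z)-1)_+$.

**Lemma 7** (Kahn [13, Theorem 1.2]). *For all $r$ and $0<\eta<1$ there is $\gamma=\gamma(r,\eta)>0$ with the following property. Suppose all edges have size at most $r$, and the edges containing any two given vertices have total weight at most $\gamma$. Then there is a matching of size at least $(1-\eta)(|w|-\text{overload})$.*

Kahn's theorem is the case of overload zero. The stated form follows by first reducing the weights at each overloaded vertex in turn.

### Flows and random paths

For every vertex $u$ of $H$, fix a set $A_u$ of $k$ neighbours of $u$. Let $\nu_u$ be the uniform probability distribution on $A_u$. A *$(u,v)$-flow* is an acyclic flow $f$ in $H$ whose net outflow at each vertex $x$ is $\nu_u(x)-\nu_v(x)$. We write $f(e)\ge0$ for the amount carried by the edge $e$.

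Such a flow defines a random path $Q$, possibly a single vertex. Put
$$\tau(x)=\nu_u(x)+\text{inflow}(x)=\nu_v(x)+\text{outflow}(x).$$
Start at a vertex drawn from $\nu_u$. At $x$, stop with probability $\nu_v(x)/\tau(x)$, and follow an outgoing edge $e$ with probability $f(e)/\tau(x)$.

By induction along the acyclic order, $Q$ visits $x$ with probability $\tau(x)$ and uses $e$ with probability $f(e)$. Its last vertex has distribution $\nu_v$. If $Q$ avoids $u$ and $v$, then $uQv$ is a path in $H$.

## 3. The case where $n/k$ is bounded

**Proposition 8.** *Fix $C>1$ and $0<\eta<1/6$. If $k$ is large and $n\le Ck$, then $H$ has a $6\eta$-frame.*

*Proof.* Implicit constants in this proof depend on $C$ and $\eta$. If $n\le(1+\eta)k$, then by Lemma 5(a) any $k$ vertices and the edges between them will do. So assume $n>(1+\eta)k$. Put $p=k/n$ and $q=1-p\ge\eta/2$.

**A fractional routing.** For any $u,v$ and $S$, Lemma 5(b) gives
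$$|\nu_u(S)-\nu_v(S)|\le\frac1k\min(|S|,\,n-|S|,\,k,\,n-k)\le\frac2{k^2}\,\partial S .$$
By the max-flow min-cut theorem, there is a $(u,v)$-flow carrying at most $2/k^2$ on each edge. Fix one for each non-edge $uv$, and consider its random path $Q$. Each of the following events has probability at most $\eta$.

- $Q$ has more than $4C/\eta$ edges. Indeed, its expected length is at most $2m/k^2\le4C$.
- $Q$ visits a vertex with $\tau(x)<\eta/n$.
- $Q$ visits $u$ or $v$. Indeed, $\tau(x)\le1/k+2n/k^2=O(1/k)$ for all $x$.

For each outcome $Q$ avoiding these events, give the path $P=uQv$ weight $w(P)$ equal to the probability of that outcome. The paths of each non-edge then have total weight between $1-3\eta$ and $1$.

If $P$ has $j$ internal vertices, then $j=O(1)$ and
$$w(P)\le\frac1k\Big(\frac{2n}{\eta k^2}\Big)^{j-1}=O(k^{-j}).$$
Only $O(n^{j-1})$ such paths contain three given vertices. Hence, summing over all non-edges,
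$$\text{the paths containing any three given vertices have total weight }O(1/k). \tag{2}$$

**Random branch vertices.** Put each vertex in $T$ independently with probability $p$. For a path $P$ with $j$ internal vertices, set $w_T(P)=q^{-j}w(P)$ if $P$ is a $T$-path, and $w_T(P)=0$ otherwise.

Form a hypergraph whose vertices are the pairs of vertices of $H$. A path $P$ with ends $u,v$ gives the hyperedge $E(P)\cup\{uv\}$, of weight $w_T(P)$. By (2), the hyperedges containing two given pairs have total weight $O(1/k)$.

Fix a pair $z$ and condition on $z\cap T$. The expected load of $z$ is at most $1$ in every case.

- If $z$ is a non-edge, its load is zero unless $z\subseteq T$. In that case the expected load is the $w$-weight of its paths, which is at most $1$.
- If $z$ is an edge inside $T$, its load is zero.
- If $z=ux$ is an edge with $u\in T$ and $x\notin T$, only paths ending at $u$ contribute. There are at most $n-k$ non-edges at $u$, so the expected load is at most $\dfrac pq\cdot\dfrac{n-k}k=1$.
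- If $z$ is an edge disjoint from $T$, the expected load is at most $\dfrac{p^2}{q^2}\cdot\dfrac{(n-k)^2}2\cdot\dfrac2{k^2}=1$.

The contributions of two paths to this load are conditionally independent unless the paths share a vertex outside $z$. The contributing paths have total $w$-weight $O(1)$, so by (2) the conditional variance is $O(1/k)$. The expected overload is therefore $O(n^2k^{-1/2})\le\eta k^2$.

Let $\bar m$ be the number of non-edges of $H$. The expected number of non-edges inside $T$ is $p^2\bar m\le k^2/2$, and $\mathbb E|w_T|\ge(1-3\eta)p^2\bar m$.

A matching of positive-weight hyperedges gives edge-disjoint $T$-paths that join distinct non-adjacent pairs and use no edge inside $T$. Take such a matching from Lemma 7, and join the adjacent pairs of $T$ by their edges. The expected number of pairs of $T$ left unjoined is at most
$$4\eta p^2\bar m+\eta k^2\le3\eta k^2 .$$
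With probability at least $1/2$ this number is at most $6\eta k^2$. Also $|T|\ge(1-\eta)k$ with probability $1-o(1)$. Some outcome has both properties. ∎

## 4. The case where $n/k$ is large

In this section $n\ge2k$, and implicit constants depend only on $\varepsilon$. We use electrical flows and estimate them by Nash's heat-kernel argument [22].

**Lemma 9.** *For every $\beta>0$ there is $C=C(\beta,\varepsilon)$ such that the following holds if $n\ge Ck$. There are $(u,v)$-flows $f_{uv}$, for all $u,v\in V(H)$, with*
$$\sum_ef_{uv}(e)^2=O(k^{-2})\qquad\text{and}\qquad\sum_eF(e)^2\le\beta k^{-2},$$
*where $F(e)=n^{-2}\sum_{u,v}f_{uv}(e)$.*

*Proof.* For $h:V(H)\to\mathbb R$ write
$$\|h\|_1=\sum_x|h(x)|\deg x,\qquad\|h\|^2=\sum_xh(x)^2\deg x,\qquad\mathcal E(h)=\sum_{xy\in E(H)}(h(x)-h(y))^2 .$$

We first prove the following inequality. If $\sum_xh(x)\deg x=0$, $\|h\|_1\le2$ and $0<\lambda=\|h\|^2\le2/k^2$, then
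$$\mathcal E(h)\ge c\,\lambda\,(k^2\lambda)^{2/5},\qquad\text{where }c=c(\varepsilon)>0. \tag{3}$$

Let $\mu$ be a degree-weighted median of $h$. Then $\|h-\mu\|_1\le2$ and $\|h-\mu\|^2\ge\lambda$. After changing signs if necessary, $g_0=(h-\mu)_+$ satisfies $\|g_0\|^2\ge\lambda/2$.

Put $g=(g_0-\lambda/16)_+$. Since $g^2\ge g_0^2-\lambda g_0/8$, we have $\|g\|^2\ge\lambda/4$. The support of $g$ has volume at most $\min(m,32/\lambda)$. By Lemma 5(c), each subset $S$ of this support satisfies $\partial S\ge\theta\operatorname{vol}(S)$, where $\theta=\frac\varepsilon{256}(k^2\lambda)^{1/5}$.

Integrating over the level sets of $g^2$ and applying Cauchy–Schwarz gives
$$\theta\|g\|^2\le\sum_{xy\in E(H)}|g(x)^2-g(y)^2|\le\sqrt{2\mathcal E(g)}\,\|g\| .$$
So $\mathcal E(h)\ge\mathcal E(g)\ge\theta^2\lambda/8$, which is (3).

Next let $W$ be the lazy random walk operator,
$$Wh(x)=\frac12h(x)+\frac1{2\deg x}\sum_{y\sim x}h(y).$$
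It is self-adjoint for $\|\cdot\|$, with spectrum in $[0,1]$. Hence $\|Wh\|^2\le\|h\|^2-\frac12\mathcal E(h)$. It preserves nonnegativity and the sum $\sum_xh(x)\deg x$, and it does not increase $\|\cdot\|_1$.

Put $h_u(x)=\nu_u(x)/\deg x$. Then $h_u\ge0$, $\|h_u\|_1=1$ and $\|h_u\|^2\le k^{-2}$. Let $y_i=k^2\|W^i(h_u-h_v)\|^2$, so that $y_0\le2$. By (3), $y_{i+1}\le y_i-\frac c2y_i^{7/5}$. While $y_i$ stays positive, $y_i^{-2/5}$ therefore grows by at least $c/5$ at each step. Thus
$$\|W^i(h_u-h_v)\|=O\big((i+1)^{-5/4}/k\big). \tag{4}$$

Define $g_{uv}=\frac12\sum_{i\ge0}W^i(h_u-h_v)$. Then $2(I-W)g_{uv}=h_u-h_v$, that is,
$$\sum_{y\sim x}\big(g_{uv}(x)-g_{uv}(y)\big)=\nu_u(x)-\nu_v(x).$$
Sending $|g_{uv}(x)-g_{uv}(y)|$ along each edge $xy$, towards the smaller value, gives a $(u,v)$-flow $f_{uv}$. By (4),
$$\sum_ef_{uv}(e)^2\le2\|g_{uv}\|^2=O(k^{-2}).$$

Finally, let $u$ and $v$ be independent uniformly random vertices. A vertex $x$ lies in at most $\deg x$ of the sets $A_u$, so $\mathbb Eh_u(x)\le1/(kn)$. Therefore
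$$\big\|\,\mathbb E|W^i(h_u-h_v)|\,\big\|\le2\|W^i\mathbb Eh_u\|\le\frac{2\sqrt{2m}}{kn}\le\frac4{k\sqrt C}.$$
By the triangle inequality, the left side also satisfies the bound in (4). Hence
$$\Big(\sum_eF(e)^2\Big)^{1/2}\le\sqrt2\,\big\|\,\mathbb E|g_{uv}|\,\big\|=O\Big(\frac1k\sum_{i\ge0}\min\big(C^{-1/2},(i+1)^{-5/4}\big)\Big).$$
The last sum tends to $0$ as $C\to\infty$. ∎

**Proposition 10.** *For every $0<\eta<1/6$ there is $C=C(\eta,\varepsilon)$ such that $H$ has a $4\eta$-frame whenever $k$ is large and $n\ge Ck$.*

*Proof.* Choose an integer $J$ with $J^{-1/2}\le\eta$ and $1/J\le\gamma(3,\eta)$. Then choose $\beta$ small, $C$ large and $k$ large, in that order.

Pick $u_1,\dots,u_k$ independently and uniformly from $V(H)$, and let $T=\{u_1,\dots,u_k\}$. Given these vertices, draw $J$ random paths from $f_{u_iu_j}$ for each $i<j$, all independently. Call a sample $Q$ for the pair $\{i,j\}$ *bad* if one of the following occurs.

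1. *$u_i$ or $u_j$ is repeated in the list.* This has probability at most $2/C$.

2. *$Q$ contains $u_l$ for some $l\notin\{i,j\}$.* Such a $u_l$ is independent of $Q$. By Cauchy–Schwarz the probability is at most
$$\frac kn\Big(1+\sum_eF(e)\Big)\le\frac1C+\sqrt{2\beta/C}.$$

3. *$Q$ contains $u_i$ or $u_j$.* Since $u\notin A_u$, the path then uses an edge at that vertex. Given the list, the probability for $u_i$ is $O(\sqrt{\deg u_i}/k)$ by Cauchy–Schwarz, and similarly for $u_j$. As $\mathbb E\deg u_i\le4k$, the total probability is $O(k^{-1/2})$.

4. *$Q$ shares an edge with another sample.* A sample for a disjoint index pair is independent of $Q$, and shares an edge with it with probability at most $\sum_eF(e)^2$. For each of the at most $2Jk$ other samples, conditioning on the list and applying Cauchy–Schwarz gives probability $O(k^{-2})$. The total is at most $J\beta+O(J/k)$.

5. *$Q$ has the same first vertex, or the same last vertex, as another sample for $\{i,j\}$.* This has probability at most $2J/k$.

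So each sample is bad with probability at most $\eta$.

To a good sample for $\{i,j\}$, running from $x$ to $y$, associate the triple $\{\{i,j\},(i,x),(j,y)\}$ with weight $1/J$. By condition 5, two triples share at most one element. Each element $\{i,j\}$ has load at most $1$.

Given the list, there are $k^2$ possible elements $(i,x)$. The load of each is at most $1/J$ times a binomial variable with parameters $J(k-1)$ and $1/k$. This scaled variable has mean at most $1$ and variance at most $1/J$. So the expected overload is at most $k^2J^{-1/2}\le\eta k^2$.

By Lemma 7, some outcome has a matching of at least $\binom k2-2\eta k^2$ triples. The corresponding paths $u_iQu_j$ are $T$-paths joining distinct pairs. Their end edges are distinct because the triples form a matching. Their other edges avoid $T$ and are distinct by condition 4.

Finally, $\binom{|T|}2\ge\binom k2-2\eta k^2$ implies $|T|\ge(1-4\eta)k$. ∎

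**Proof of Theorem 1.** Choose $\eta>0$ with $5\sqrt{6\eta}\le\varepsilon/2$, and take $C$ from Proposition 10. For large $d$, either Proposition 8 or Proposition 10 gives a $6\eta$-frame in $H$. Lemma 6 then gives a strong clique immersion of order at least $(1-\varepsilon/2)k-1\ge(1-3\varepsilon)d$. ∎

## 5. Proof of Corollary 2

Let $r=\chi(G)$. By passing to a subgraph, assume that $G$ is $r$-critical.

**Part 1.** If the minimum degree exceeds $4r/3$, apply Theorem 1 with $d=\lfloor2r/3\rfloor$. Otherwise we use the standard Kempe chain argument (see [1, 11]).

Take $v$ with $\deg v\le4r/3$, and colour $G-v$ with $r-1$ colours. Every colour appears on $N(v)$. So at least $2(r-1)-\deg v\ge2r/3-2$ colours appear there exactly once. For such a colour $i$, let $x_i$ be the neighbour of $v$ that has it.

Any two of these vertices $x_i,x_j$ are joined by a path using only the colours $i$ and $j$. Otherwise a Kempe interchange would free a colour for $v$. These paths are edge-disjoint, and none contains a third vertex $x_l$. They form a strong clique immersion of order at least $2r/3-2$.

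**Part 2.** Kostochka and Stiebitz [17] (see also [15, §1.1]) proved that, for fixed $s$, every $K_s$-free $r$-critical graph has average degree at least $(2-o(1))r$. Apply Theorem 1. ∎

## 6. Proof of Theorem 3

Take disjoint sets $L_1,\dots,L_8$ of size $4s$ and $R_1,\dots,R_8$ of size $16s$. Let $P$ be the complete graph on these $160s$ vertices, with all edges between $L_i$ and $R_i$ removed for each $i$. Put $L=\bigcup_iL_i$, so $|L|=32s$.

Form $G$ from $P$ and a second copy $P'$ by adding a $12s$-regular bipartite graph between $L$ and its copy. Call its $384s^2$ edges *cross edges*. A vertex of $R_i$ has degree $160s-1-4s$, and a vertex of $L_i$ has degree $160s-1-16s+12s$. So $G$ is $(156s-1)$-regular.

Suppose that $G$ has an immersion of $K_{155s}$ with branch set $T$. By symmetry, assume that $b=|T\cap V(P')|\le|T|/2$. Counting cross edges gives $b(155s-b)\le384s^2$, so $b<3s$. Hence the set $A=V(P)\setminus T$ has size $5s+b\le8s$.

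Call a path of the immersion *special* if, for some $i$, it runs from $T\cap L_i$ to $T\cap R_i$ and its second vertex is not in $A$.

**Lower bound.** A vertex $u\in T\cap L_i$ starts $16s-|A\cap R_i|$ paths to $T\cap R_i$. It has at most $|A\setminus R_i|$ neighbours in $A$. So it starts at least $16s-|A|\ge8s$ special paths. Since $|T\cap L|\ge24s$, there are at least $192s^2$ special paths.

**Upper bound.** Consider a special path. If its second vertex lies in $P$, that vertex is a branch vertex. It is internal to the path, because there are no edges between $L_i$ and $R_i$. If its second vertex lies in $P'$, the path returns to $P$ along a cross edge, at an internal vertex belonging to $L$. That vertex lies in $T$ or in $A$.

Thus every special path has an internal branch vertex or uses a cross edge with an end in $A$.

Each branch vertex has only $s$ edges beyond the $155s-1$ used by its own paths. So at most $155s\cdot s/2$ paths have an internal branch vertex. At most $8s\cdot12s$ cross edges have an end in $A$. The number of special paths is therefore at most
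$$77.5s^2+96s^2<192s^2,$$
a contradiction. ∎

## 7. Proof of Theorem 4

We use the theorem of Gauthier, Le and Wollan [11] that every graph of minimum degree at least $7r+7$ has a weak immersion of $K_r$.

Put $D=50t$, so that $10^4t=200D$. Let $G$ be a minimal graph that is not $200D$-colourable. We find a totally odd strong immersion of $K_t$ in $G$.

Let $(V_0,V_1)$ be a maximum cut of $G$. Let $B$ be the spanning bipartite subgraph formed by its edges, and let $M$ be the spanning subgraph formed by the other edges. Switching the sides of all vertices in a set $S$ cannot enlarge the cut, so
$$\partial_MS\le\partial_BS\qquad\text{for all }S\subseteq V(G). \tag{5}$$
Since $G$ has minimum degree at least $200D$, it follows that $B$ has minimum degree at least $100D$.

Each of our paths will lie in $B$, except possibly for one end edge in $M$. This lets us shorten walks to paths without changing their parity.

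### Step 1. Candidate branch vertices

For $X\subseteq V(G)$ put
$$\Phi(X)=\sum_{v\in X}\min\big(D,\,|N_B(v)\setminus X|\big).$$
Choose $X$ minimal subject to $|X|\ge6D$ and $\Phi(X)\le4D^2$. Such a set exists, since $V(G)$ qualifies. Let $Y$ consist of the vertices of $X$ with fewer than $D$ $B$-neighbours outside $X$. Then $|X\setminus Y|\le4D$.

We claim that at least $6t$ vertices of $Y$ have $M$-degree at least $15D$. Suppose not, and let $Z$ be the set of the other vertices of $Y$. Then $|X\setminus Z|\le5D$, so $Z\neq\emptyset$. Each vertex of $Z$ is incident with fewer than $15D+D+5D=21D$ edges that are not in $B[Z]$.

Colour $G-Z$ with $200D$ colours. Extend the colouring greedily, using the first $100D$ colours on $Z\cap V_0$ and the last $100D$ on $Z\cap V_1$. The edges of $B[Z]$ impose no constraint, so the extension succeeds. This contradiction proves the claim.

Fix a set $T\subseteq Y$ of $6t$ vertices of $M$-degree at least $15D$. Note that $|T|\le D$. For each $u\in T$, *mark* $14D$ edges of $M$ from $u$ to $V(G)\setminus T$.

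The graph $B[Y\setminus T]$ is nonempty and has minimum degree at least $94D\ge7\cdot12D+7$. So it contains a weak immersion of $K_{12D}$. Denote its branch set by $A$ and its paths by $Q_{ab}$, and call these the *hub paths*.

We need one connectivity property. If $X\setminus T$ is partitioned into sets $S_1,S_2$, each of size at least $6D$, then
$$e_B(S_1,S_2)>D^2. \tag{6}$$
Indeed, the minimality of $X$ gives
$$8D^2<\Phi(S_1\cup T)+\Phi(S_2\cup T)\le\Phi(X)+2D|T|+2e_B(S_1,S_2),$$
and $\Phi(X)+2D|T|\le6D^2$.

### Step 2. Routes to the hub

A *route* from $u\in T$ consists of an edge $uy$ with $y\notin T$, followed by a trail in $B-T$ from $y$ to $A$. The trail may have length zero. The route has *type* $B$ or $M$ according to its first edge. A family of routes is *admissible* if the routes are edge-disjoint and at most $9t$ of them end at each vertex of $A$.

**Claim.** *There is an admissible family consisting of $2t$ routes of each type from each of $2t$ vertices of $T$.*

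*Proof.* Give every edge of $B-T$ capacity $1$. Add a source, a sink and the following arcs.

- For each $a\in A$, add an arc of capacity $9t$ from $a$ to the sink.
- For each $u\in T$, add a node $u^*$, an arc of capacity $2t$ from the source to $u^*$, and unit arcs from $u^*$ to the vertices of $N_B(u)\setminus T$.
- For each marked edge $uy$ with $u\in T$, add a *marked* unit arc from the source to $y$.

Consider a cut, and let $S$ be the set of vertices of $G-T$ on its source side.

Suppose first that $|S\cap X|\ge6D$. If $|X\setminus(S\cup T)|\ge6D$, then the cut has capacity more than $D^2$ by (6). Otherwise $|S\cap A|>6D$, and the arcs to the sink contribute more than $54Dt>D^2$. Note that $D^2\ge(2t+7D)|T|$.

Suppose next that $|S\cap X|<6D$. Each $u\in T$ then has fewer than $7D$ $B$-neighbours in $S$, and so at least $92D$ outside $S\cup T$. Hence the arcs at each $u^*$ contribute at least $2t$. By (5),
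$$e_M(S,T)\le\partial_BS\le\partial_{B-T}S+7D|T| .$$
So the marked arcs and the edges of $B-T$ together contribute at least
$$14D|T|-e_M(S,T)+\partial_{B-T}S\ge7D|T| .$$

Thus every cut has capacity at least $(2t+7D)|T|$. Without the marked arcs, every cut still has capacity at least $2t|T|$.

Start with an integral flow that saturates all arcs from the source to the nodes $u^*$. Augment it to a maximum flow in the whole network. Augmenting paths never decrease the flow on an arc leaving the source. We obtain an admissible family with $2t$ routes of type $B$ from each $u\in T$, and at least $7D|T|=42Dt$ routes of type $M$ in total.

If fewer than $2t$ vertices had at least $2t$ routes of type $M$, that total would be at most $28Dt+12t^2<42Dt$. So at least $2t$ vertices have that many. Discard the surplus routes. ∎

### Step 3. Keeping most hub paths free

We use a rerouting argument of a standard kind (compare [21, §3]).

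Write the trail of each of the $8t^2$ routes as a sequence of *segments*. A segment is either a single edge lying on no hub path, or a subpath of a hub path with at least one edge. Among admissible families with the same first edges, choose the family and its segments so that the total number of segments is least.

Call a hub path *touched* if some route uses one of its edges. Call $a\in A$ *full* if $9t$ routes end there. Fewer than $t$ vertices are full.

Suppose $Q_{ab}$ is touched and $a$ is not full. Consider the segment on $Q_{ab}$ nearest to $a$, and let $z$ be its first vertex along its route. This segment must be the last one of its route. Otherwise we could replace it and all later segments by the subpath of $Q_{ab}$ from $z$ to $a$. That would give an admissible family with fewer segments.

So at most $8t^2+\binom t2<9t^2$ hub paths are touched. Call $a\in A$ *bad* if at least $200t$ touched hub paths end at $a$, and *good* otherwise. There are at most $0.09t$ bad vertices, so fewer than $t^2$ routes end at bad vertices.

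Hence fewer than $t$ of our $2t$ vertices have more than $t$ such routes. Choose a set $T'$ of $t$ others. Each vertex of $T'$ has at least $t$ routes of each type that end at good vertices.

### Step 4. Joining the routes

For each pair $u,v\in T'$, take an unused route from $u$ and an unused route from $v$, both ending at good vertices. If $u$ and $v$ lie on different sides of $(V_0,V_1)$, take two routes of type $B$. Otherwise take one route of each type.

Let the two routes end at $a$ and $b$. If $a\ne b$, connect them through two untouched and unused hub paths $Q_{ac}$ and $Q_{cb}$. We require that $c$ has served as such a middle vertex fewer than $t$ times.

A suitable $c$ exists. At each of $a$ and $b$, fewer than $200t$ hub paths are touched and at most $9t+2t$ have been used. At most $t/2$ vertices have served $t$ times. So at most $2+422t+t/2<600t=|A|$ choices are excluded.

We now have edge-disjoint trails $u,y,\dots,z,v$, one for each pair of $T'$, whose portions from $y$ to $z$ lie in $B-T$. By the choice of types, $y$ and $z$ lie on different sides of $(V_0,V_1)$. Shorten each such portion to a path in $B-T$. This path has odd length, and adding the two end edges gives an odd path from $u$ to $v$ with no internal vertex in $T'$.

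These paths form a totally odd strong immersion of $K_t$. ∎

## References

1. F. N. Abu-Khzam and M. A. Langston, Graph coloring and the immersion order, *Lecture Notes in Comput. Sci.* 2697 (2003), 394–403.
2. S. Bustamante, Totally odd clique immersions in graphs with bounded independence number, arXiv:2611.28470.
3. S. Bustamante, D. A. Quiroz, M. Stein and J. Zamora, Clique immersions and independence number, *European J. Combin.* 106 (2022).
4. K. L. Collins and M. E. Heenehan, Constructing graphs with no immersion of large complete graphs, arXiv:1206.1545.
5. J. C. Dahlke, The Abu-Khzam–Langston conjecture for graphs with $\alpha(G)=2$, arXiv:2605.28159.
6. Z. Deng and C. Wu, Strong complete immersions in graphs with independence number two, arXiv:2611.00956.
7. M. DeVos, Z. Dvořák, J. Fox, J. McDonald, B. Mohar and D. Scheide, A minimum degree condition forcing complete graph immersion, *Combinatorica* 34 (2014).
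8. M. DeVos, K. Kawarabayashi, B. Mohar and H. Okamura, Immersing small complete graphs, *Ars Math. Contemp.* 3 (2010), 139–146.
9. Z. Dvořák and L. Yepremyan, Complete graph immersions and minimum degree, *J. Graph Theory* 88 (2018); arXiv:1512.00513.
10. H. Echeverría, A. Jiménez, S. Mishra, A. Pastine, D. A. Quiroz and M. Yépez, Totally odd subdivisions in Kneser graphs, preprint (2025). The conjecture is restated in [21, §1].
11. G. Gauthier, T.-N. Le and P. Wollan, Forcing clique immersions through chromatic number, *European J. Combin.* 81 (2019); arXiv:1703.08235.
12. A. Jiménez, D. A. Quiroz and C. Thraves Caro, Totally odd immersions in line graphs, *Discrete Math.* 347 (2024).
13. J. Kahn, A linear programming perspective on the Frankl–Rödl–Pippenger theorem, *Random Structures Algorithms* 8 (1996), 149–157.
14. K. Kawarabayashi, Totally odd subdivisions and parity subdivisions: structures and coloring, *Proc. SODA* (2013).
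15. T. Kelly and L. Postle, On the density of critical graphs with no large cliques, arXiv:1911.02661.
16. J. Komlós and E. Szemerédi, Topological cliques in graphs II, *Combin. Probab. Comput.* 5 (1996).
17. A. V. Kostochka and M. Stiebitz, On the number of edges in colour-critical graphs and hypergraphs, *Combinatorica* 20 (2000).
18. F. Lescure and H. Meyniel, On a problem upon configurations contained in graphs with given chromatic number, *Ann. Discrete Math.* 41 (1989).
19. H. Liu, G. Wang and D. Yang, Clique immersion in graphs without a fixed bipartite graph, arXiv:2011.10961.
20. W. Mader, Existenz $n$-fach zusammenhängender Teilgraphen in Graphen genügend grosser Kantendichte, *Abh. Math. Sem. Univ. Hamburg* 37 (1972).
21. C. McFarland, Coloring graphs with no totally odd clique immersion, arXiv:2508.08119.
22. J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958).
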